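# On the $L^q$ dimensions of overlapping planar self-affine measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the $L^q$ dimensions, $q>1$, of dominated planar self-affine measures whose cylinders may overlap heavily. Under the assumptions of the Hochman–Rapaport theorem, they take the value predicted by Falconer for all $q$ close to $1$. For an explicit dense class of systems, they do so for every $q>1$.

## 1. Introduction

### 1.1. The theme of the paper

Consider a planar iterated function system (IFS)
$$\mathcal S=\{S_i(x)=A_ix+v_i\}_{i=1}^N,\qquad N\ge2,$$
where the $A_i$ are invertible and $\|A_i\|<1$. A positive probability vector $p$ defines the self-affine measure $\mu=\sum p_iS_i\mu$. For $q>1$, its $L^q$ dimension is
$$D_q(\mu)=\lim_{K\to\infty}\frac{\log\sum_Q\mu(Q)^q}{(1-q)K},$$
if the limit exists. Here $Q$ runs over the dyadic squares of side $2^{-K}$, and logarithms are to base $2$.

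Falconer [Fa] found a number $d_q$ which equals $D_q(\mu)$ for almost all translations, provided that $q\le2$ and $\|A_i\|<1/2$. His argument does not decide the matter for any given system. We prove $D_q(\mu)=d_q$ for given systems **with overlaps**:

- for $q$ close to $1$, assuming irreducibility, no common fixed point and exponential separation (Theorem 4.1);
- for every $q>1$, under an algebraic condition which holds on a dense set of systems (Theorem 4.2).

Throughout, $\mathcal S$ is *dominated*: the ratio of the smaller to the larger singular value of $A_{i_1}\cdots A_{i_n}$ decays exponentially in $n$, uniformly in the word. Matrices with positive entries are an example. We do not treat non-dominated systems.

Our starting point is an idea of Bárány, Rams and Simon [BRS]. They record each cylinder together with the direction of its long side. If the projection along the short side is evenly spread, then cylinders which cross at a definite angle behave like a two-dimensional measure. So only tangential overlaps can lower the dimension. They exclude these by assumption, and count the crossings by induction along a chain of scales. We keep this division and apply it to the ergodic measures which carry the $L^q$ norm. The tangential overlaps are then controlled by another induction over scales.

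### 1.2. History

The Hausdorff dimension of planar self-affine measures was found by Bárány, Hochman and Rapaport [BHR] in the separated case, and by Hochman and Rapaport [HR] in the presence of overlaps. Both papers build on Hochman's work [Ho] on self-similar measures. The $L^q$ counterpart of [Ho] is due to Shmerkin [Sh]; see also [SU]. Jordan and Rapaport [JR] deduced from it the dimension of all ergodic measures on exponentially separated self-similar sets. Usuki [Us] observed that common fixed points obstruct the analogous $L^q$ formula for Möbius systems.

Much less is known about $L^q$ dimensions of self-affine measures. Barral and Feng [BF] extended the almost sure theory, and Fraser [Fr] treated box-like carpets. Deterministic results for irreducible systems were obtained by Fraser and Kempton [FK] and by Batsis, Käenmäki and Kempton [BKK], under separation and further hypotheses on projections. The correlation dimension computed in [BRS] concerns transversal triangular systems. We know of no earlier $L^q$ counterpart of [HR].

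Besides the idea from [BRS], we borrow linearization from [BHR]. From [HR] we take the alternative of whether the long direction is a function of the point, and the role of affine vector fields in that alternative.

### 1.3. The expected value

For a finite word $w$, let $S_w,A_w,p_w$ be the usual products and let $\alpha_1(w)\ge\alpha_2(w)$ be the singular values of $A_w$. For $0\le s\le2$ put $\varphi^s=\alpha_1^{\min(s,1)}\alpha_2^{(s-1)^+}$. Falconer's value is
$$d_q=\sup\Big\{s\in[0,2]:\ \sum_w p_w^q\,\varphi^s(w)^{1-q}<\infty\Big\}.$$

### 1.4. Notation

Let $\Sigma=\{1,\dots,N\}^{\mathbb Z}$, with shift $\sigma$. We call $\omega^-=(\omega_n)_{n\le0}$ the past and $(\omega_n)_{n\ge1}$ the future. Write $\omega|n=\omega_1\cdots\omega_n$ and $x(\omega)=\lim S_{\omega|n}(0)$. Then $\mu$ is the law of $x$ under $\mathbb P=p^{\mathbb N}$. We put the origin at the fixed point of $S_1$.

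Set $q'=q/(q-1)$ and $a\wedge b=\det(a,b)$. Let $[a]_k=\lfloor2^ka\rfloor$, taken coordinatewise for vectors and affine maps. Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $\mathrm{KL}$.

### 1.5. Furstenberg directions

By domination [BG], there are Hölder continuous line fields $E(\omega)$, depending on the future only, and $F(\omega)$, depending on the past only. They are uniformly transversal, and
$$A_{\omega|t}E(\sigma^t\omega)=E(\omega),\qquad A_{\omega|t}F(\sigma^t\omega)=F(\omega).$$
The contraction ratios of these two restrictions are comparable to $\alpha_1(\omega|t)$ and $\alpha_2(\omega|t)$.

Fix a unit vector $e_0\in E(111\ldots)$. Choose $f_\omega\in F(\omega)$ with $e_0\wedge f_\omega=1$, and put $\pi_\omega(v)=v\wedge f_\omega$. Then
$$x=y_1e_0+y_2f_\omega,\qquad y_1=\pi_\omega(x),\quad y_2=e_0\wedge x.$$
Define $r_{i,t}$ by $\pi_\omega A_{\omega|t}=r_{1,t}\pi_{\sigma^t\omega}$ and $A_{\omega|t}f_{\sigma^t\omega}=r_{2,t}f_\omega$. Thus $|r_{i,t}|\asymp\alpha_i(\omega|t)$.

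Let $\mathcal B_0,\mathcal B_1,\mathcal B_2$ be the $\sigma$-algebras generated by the *states*
$$s_0=\omega^-,\qquad s_1=(\omega^-,y_1),\qquad s_2=(\omega^-,x).$$
The $\sigma$-algebra $\mathcal B_i^t=\sigma^{-t}\mathcal B_i$ is generated by $\mathcal B_i$ and $\omega|t$. For $i=1,2$,
$$y_i=T_{i,t}+r_{i,t}\,y_i\circ\sigma^t,\tag{1.1}$$
where $T_{1,t}=\pi_\omega(S_{\omega|t}0)$ and $T_{2,t}=e_0\wedge S_{\omega|t}((y_1\circ\sigma^t)e_0)$. Both $T_{i,t}$ and $r_{i,t}$ are $\mathcal B_{i-1}^t$-measurable.

### 1.6. Lyapunov exponents, entropies and exponential separation

For an invariant measure $\nu$ on $\Sigma$, put
$$\chi_i=-\int\log|r_{i,1}|\,d\nu,\qquad h_i=H(\omega_1|\mathcal B_i),\qquad \mathsf D=-\int\log p_{\omega_1}d\nu-h_0 .$$
Then $0<\chi_1<\chi_2$ and $\mathsf D\ge0$, and $h_0$ is the entropy of $\nu$. Moreover,
$$H(\omega|t\mid\mathcal B_i)=th_i,\qquad I(\omega|t\,;\omega^-)=o(t).\tag{1.2}$$

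We call $\mathcal S$ *exponentially separated* if there is $c>0$ such that, for infinitely many $n$, we have $\|S_w-S_{w'}\|>c^n$ for all distinct words $w,w'$ of length $n$.

## 2. Theorems of Hochman and Feng

Let $H_l(a)$ be the entropy of a measure $a$ on the line with respect to the dyadic intervals of length $2^{-l}$. Put $a_u=H_{u+l_0}(a)-H_u(a)$.

**Theorem 2.1** (Hochman [Ho, Theorem 2.7]). *Given $\varepsilon>0$ and $l_0$, there is $\delta>0$ such that the following holds for all large $l$. If $a,b$ are probability measures on $[0,1)$ and $H_l(a*b)<H_l(b)+\delta l$, then all but $\varepsilon l$ of the integers $1\le u\le l$ satisfy $b_u\ge(1-2\varepsilon)l_0$ or $a_u\le2\varepsilon l_0$.*

**Theorem 2.2** (Feng [Fe, Theorems 1.3 and 1.4]). *Let $\nu$ be ergodic and put $\gamma_i=(h_{i-1}-h_i)/\chi_i$. Almost surely, the law of $y_i$ given $\mathcal B_{i-1}$ is exact dimensional of dimension $\gamma_i$. The law of $x$ given $\mathcal B_0$ is exact dimensional of dimension $\gamma_1+\gamma_2$.*

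In particular,
$$H([y_i]_m|\mathcal B_{i-1})=\gamma_im+o(m),\qquad H([x]_m|\mathcal B_0)=(\gamma_1+\gamma_2)m+o(m).\tag{2.1}$$
We also need a local version. Let $\tau_i(k)$ be the first $t$ with $\alpha_i(\omega|t)\le2^{-k}$.

**Corollary 2.3.** *Let $\nu$ be ergodic. There are random variables $\delta_{k,l}\ge0$ such that*
$$-\log\nu\big([y_i]_{k+l}\,\big|\,\mathcal B_{i-1}^{\tau_i(k)},[y_i]_k\big)\ge\gamma_il-\delta_{k,l},\qquad \limsup_{K\to\infty}\frac1K\sum_{k<K}\mathbb E\,\delta_{k,l}=o(l).$$

*Proof.* Let $\eta_\omega$ be the law of $y_i$ given $\mathcal B_{i-1}$, and put $\delta_l=(\gamma_il+\log\eta_\omega B(y_i,C2^{-l}))^+$. Exact dimensionality gives $\mathbb E\delta_l=o(l)$. By (1.1), for a suitable $C$ the first inequality holds with
$$\delta_{k,l}=\delta_l\circ\sigma^{\tau_i(k)}-\log\nu\big([y_i]_k\,\big|\,\mathcal B_{i-1}^{\tau_i(k)}\big).$$
The last term has bounded mean. Also $\tau_i(k)=O(k)$, and $k\mapsto\tau_i(k)$ has bounded multiplicity. So the second claim follows from the invariance of $\nu$. ∎

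## 3. The trivial inequality and further notation

### 3.1. The trivial inequality

**Lemma 3.1** (Falconer [Fa]). *The upper limit in the definition of $D_q(\mu)$ is at most $d_q$.*

*Proof.* We may assume $d_q<2$. Let $d_q<s\le2$. Then $\sum_{|w|=n}p_w^q\varphi^s(w)^{1-q}>1$ for some $n$, since otherwise the series would converge for all smaller exponents. The summand is supermultiplicative. Hence its sum over any finite stopping set of words built from $n$-blocks is at least $1$.

Stop when $\alpha_{\lceil s\rceil}(w)\asymp2^{-K}$. The support of $S_w\mu$ then meets $O(2^{sK}\varphi^s(w))$ squares. By Hölder's inequality,
$$\sum_Q\mu(Q)^q\ge\sum_wp_w^q\sum_QS_w\mu(Q)^q\gtrsim2^{-s(q-1)K}.\qquad∎$$

### 3.2. Further notation

Many statements below depend on a parameter $n\to\infty$. We write *w.h.p.* for "with probability tending to $1$".

A variable with $2^{O(n)}$ possible values is *essentially determined* by $\mathcal C$ if its entropy given $\mathcal C$ is $o(n)$. This holds if, w.h.p., $\mathcal C$ confines it to $2^{o(n)}$ values.

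For ergodic $\nu$, w.h.p. every block $w$ within the first $O(n)$ letters satisfies $\alpha_i(w)=2^{-\chi_i|w|+o(n)}$. We use this without comment.

**Lemma 3.2.** *For invariant $\nu$,*
$$h_i=\inf_g\int-\log g(\omega_1|s_i)\,d\nu,\tag{3.1}$$
*where $g(\cdot|s)$ is a probability vector, uniformly positive and uniformly continuous in $s$.*

*Consequently, let $\mathbf j$ be a block of $j=O(n)$ consecutive letters. Suppose that at all but $o(n)$ positions $t$, the letters of $\mathbf j$ up to $t$, together with $\mathcal C$, give $s_i\circ\sigma^t$ with error $o(1)$ w.h.p. Then $H(\mathbf j|\mathcal C)\le jh_i+o(n)$.*

*Proof.* For (3.1), mix the conditional law of $\omega_1$ with a small multiple of the uniform law, and approximate it in $L^1$ by continuous functions. For the second claim, bound the entropy of each letter by the mean of $-\log g$, evaluated at the estimated state. ∎

## 4. The $L^q$ dimensions

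We use one of the following two sets of assumptions.

**Assumption A.**

- (A1) The matrices $A_i$ have no common invariant line.
- (A2) The maps $S_i$ have no common fixed point.
- (A3) $\mathcal S$ is exponentially separated.

**Assumption B.**

- (B1) All coefficients of the maps $S_i$ are algebraic.
- (B2) The matrices $A_i$ freely generate a free group.
- (B3) $\max_{z,z'\in\mathbb R^2}\#\{w:|w|=n,\ S_w(z)=z'\}=2^{o(n)}$.

Assumption B implies Assumption A; for (A3), use Liouville's inequality. Section 7 gives a congruence test for Assumption B.

**Theorem 4.1.** *Let $\mathcal S$ be dominated and satisfy Assumption A. For every positive probability vector $p$ there is $q_0>1$ such that $D_q(\mu)=d_q$ for all $1<q<q_0$.*

**Theorem 4.2.** *Let $\mathcal S$ be dominated and satisfy Assumption B. For every positive probability vector $p$, we have $D_q(\mu)=d_q$ for all $q>1$.*

Example 7.3 shows that $q_0$ can be arbitrarily close to $1$, and that (B3) cannot be omitted.

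### 4.1. The proof of the theorems modulo two propositions

Let $e(\omega)$ be a unit vector in $E(\omega)$. On the six-dimensional space of affine vector fields $V(z)=Bz+b$, define the functional
$$\ell_\omega(V)=e(\omega)\wedge V(x(\omega)).$$

**Definition 4.3.** An ergodic measure is *non-degenerate* if both of the following hold.

- (N1) For almost every past, there is no $V\neq0$ with $\ell_\omega(V)=0$ for almost every future conditioned on this past.
- (N2) $F$ is not almost surely a function of the future.

**Proposition 4.4.** *(i) Under Assumption A, there is $\kappa_0>0$ such that every ergodic measure with $\mathsf D<\kappa_0$ is non-degenerate.*

*(ii) Under Assumption B, every ergodic measure with $h_0>0$ is non-degenerate.*

**Proposition 4.5.** *Assume (A3), and let $\nu$ be ergodic and non-degenerate. For $i=1,2$, if $h_i>0$ then $\gamma_i=1$.*

These are proved in Sections 5 and 6. For Bernoulli measures, Proposition 4.5 goes back to [BHR] and [HR]. The measures which carry the $L^q$ norm need not be Bernoulli.

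*Proof of Theorems 4.1 and 4.2.* Under Assumption A, take $q$ so close to $1$ that $q'\kappa_0\ge\chi_1+\chi_2$ for all invariant measures. Under Assumption B, take any $q>1$. Fix $s<d_q$, and put $t_1=\min(s,1)$ and $t_2=s$. The index $i=2$ is needed only if $s>1$.

For probability vectors $a,b$ and a positive vector $c$, Jensen's inequality gives
$$H(b)+q'\,\mathrm{KL}(b\|a)+\sum b_j\log c_j\ \ge\ -\frac1{q-1}\log\sum a_j^qc_j^{1-q},\tag{4.1}$$
with equality when $b_j$ is proportional to $a_j^qc_j^{1-q}$.

*Step 1: invariant measures.* Put $\Lambda_t=\min(t,1)\chi_1+(t-1)^+\chi_2$. We claim that every invariant $\nu$ satisfies
$$h_0-h_i+q'\mathsf D\ge\Lambda_{t_i}.\tag{4.2}$$
The invariant $\sigma$-algebra lies in $\mathcal B_0$ modulo null sets. So all terms respect the ergodic decomposition, and we may assume that $\nu$ is ergodic.

Apply (4.1) to the law of $\omega|n$, with $a=(p_w)$ and $c=(\varphi^{t_i}(w))$, and let $n\to\infty$. Since $t_i<d_q$, we get $h_0+q'\mathsf D\ge\Lambda_{t_i}$. This proves (4.2) when $h_i=0$.

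Suppose that $h_i>0$. If $\nu$ is non-degenerate, Proposition 4.5 gives $h_0-h_1=\chi_1$ when $i=1$, and $h_0-h_2=\chi_1+\chi_2$ when $i=2$. Either way (4.2) follows. By Proposition 4.4, the only remaining case is that of Theorem 4.1 with $\mathsf D\ge\kappa_0$. There $q'\mathsf D\ge\Lambda_{t_i}$ by the choice of $q$.

*Step 2: arbitrary measures.* Fix a past, and let the future have an arbitrary law $\lambda$. Put $\tau=\tau_i(K)$ and $W=\omega|\tau$. Let $Y=[y_1]_K$ if $i=1$, and $Y=[x]_K$ if $i=2$. Write $\mathrm{KL}(W)$ for the relative entropy of the law of $W$ with respect to $(p_w)$. We claim that, uniformly in the past and in $\lambda$,
$$I(Y;W)+q'\,\mathrm{KL}(W)\ge-\mathbb E\log\varphi^{t_i}(W)-o(K).\tag{4.3}$$

Take any sequence of pasts and laws with $K\to\infty$. We have $\mathbb E\tau\asymp K$. Along a subsequence, the measures $(\mathbb E\tau)^{-1}\,\mathbb E\sum_{t<\tau}\delta_{\sigma^t\omega}$ converge to an invariant $\nu$. The left side of (4.3) equals
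$$-q'\,\mathbb E\log p_W-(q'-1)H(W)-H(W|Y).$$
From $Y$ and $\omega|t$ we recover $s_i\circ\sigma^t$ with error $O(2^{-K}/\alpha_i(\omega|t))$. This is as small as we please, except for boundedly many $t<\tau$. Predicting the letters one at a time with the kernels in (3.1), we obtain
$$H(W)\le(h_0+o(1))\,\mathbb E\tau,\qquad H(W|Y)\le(h_i+o(1))\,\mathbb E\tau.$$
So the left side of (4.3) is at least $(h_0-h_i+q'\mathsf D-o(1))\mathbb E\tau$. The right side is $(\Lambda_{t_i}+o(1))\mathbb E\tau$. Now (4.2) gives (4.3).

*Step 3: conclusion.* With $i=1$, (4.3) gives, uniformly in the past and in $\lambda$,
$$H([y_1]_K)+q'\,\mathrm{KL}(\lambda\|\mathbb P)\ge t_1K-o(K).\tag{4.4}$$
We deduce that
$$H([x]_K)+q'\,\mathrm{KL}(\lambda\|\mathbb P)\ge sK-o(K).\tag{4.5}$$
For $s\le1$ this is immediate. For $s>1$ take $i=2$. By the chain rule, the left side of (4.5) is the left side of (4.3) plus
$$H(Y|W)+q'\,\mathbb E\,\mathrm{KL}(\lambda_W\|\mathbb P),$$
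where $\lambda_W$ is the conditional law of the letters after $W$.

Given $W$, the variable $Y$ determines $y_1\circ\sigma^\tau$ with error $O(2^{-K}/\alpha_1(W))$. By (4.4), the displayed sum is therefore at least $K+\mathbb E\log\alpha_1(W)-o(K)$. Adding (4.3) and using $\alpha_2(W)\asymp2^{-K}$ gives (4.5).

Finally, let $\lambda$ have density proportional to $\mu(Q)^{q-1}$ on each set $\{x\in Q\}$. By the equality case of (4.1), the left side of (4.5) is then $(1-q)^{-1}\log\sum_Q\mu(Q)^q$. Let $s\uparrow d_q$ and use Lemma 3.1. ∎

## 5. Non-degenerate measures

### 5.1. Staying away from hyperplanes

Let $\nu$ be ergodic. Let $\xi(\omega)\in\mathbb R^d$ be a unit vector, defined up to sign, which is a Hölder continuous function of the future. Assume that
$$\xi(\omega)\parallel M_{\omega_1}\xi(\sigma\omega)$$
for some invertible matrices $M_i$. After normalization, there are three examples:

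- $\ell_\omega$, with $M_i=M(S_i)$, where $(M(S)\ell)(V)=\ell(A^{-1}V\circ S)$ and $A$ is the linear part of $S$;
- $(x(\omega),1)$, with the $3\times3$ matrices of the maps $S_i$;
- $\pi_\omega$, with the matrices $A_i^T$, after reversing time.

Let $\mathcal W(\omega)$ be the span of $\xi$ over the support of the law of the future given $\omega^-$. Then $M_{\omega_1}\mathcal W(\sigma\omega)\subset\mathcal W(\omega)$ almost surely. By invariance and ergodicity, this is an equality and $\dim\mathcal W$ is constant.

Conditions (N1) and (N2) say that $\mathcal W=\mathbb R^d$ in the first and third examples. Condition (N1) gives this in the second example too: apply it to $V=a(\cdot)e_0$, where $a$ is an affine function.

**Lemma 5.1.** *There are $\kappa>0$, $L>1$ and events $\Omega_n$ with $\nu(\Omega_n)\to1$ such that, for large $n$, almost every past and every unit $V\in\mathcal W$,*
$$\nu\big(\Omega_n\cap\{|\langle V,\xi\rangle|\le L^{-n}\}\,\big|\,\omega^-\big)\le2^{-\kappa n}.$$

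*Proof.* For almost every past and every unit $V\in\mathcal W$, some cylinder of positive conditional measure avoids the zeros of $\langle V,\xi\rangle$. By compactness, there are $c>0$, $n_0$ and a set $\mathcal P$ of pasts, of measure greater than $1/2$, with the following property. For a past in $\mathcal P$, each unit $V\in\mathcal W$ has an *escape word* of length $n_0$. This word has conditional probability at least $c$, and $|\langle V,\xi\rangle|\ge c$ on its cylinder.

Let $\Omega_n$ be the event that $\sigma^t\omega$ visits $\mathcal P$ at least $n/3$ times before time $n$. Let $V_t$ be the normalized orthogonal projection of $M_{\omega|t}^TV$ to $\mathcal W(\sigma^t\omega)$. For some constant $L_0$,
$$|\langle V,\xi(\omega)\rangle|\ge L_0^{-t}\,|\langle V_t,\xi(\sigma^t\omega)\rangle|.$$
So if $|\langle V,\xi\rangle|<cL_0^{-n}$, no visit at a time $t<n$ is followed by the escape word of $V_t$. On $\Omega_n$ we can successively select $n/(3n_0)$ visits at least $n_0$ apart. Each of them fails to escape with conditional probability at most $1-c$. ∎

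**Lemma 5.2.** *Let $\mathcal O_n$ be additional information whose mutual information with the future, given the past, is $o(n)$. Sample $\dim\mathcal W$ futures, conditionally independent given the past and $\mathcal O_n$. Then, w.h.p., their vectors $\xi$ span a parallelepiped of volume at least $2^{-o(n)}$.*

*Proof.* Given the earlier samples, choose a unit $V\in\mathcal W$ orthogonal to their vectors. The conditional law of the next sample has mean relative entropy $o(n)$ with respect to $\nu(\cdot|\omega^-)$. Apply the inequality
$$P'(B)\le\frac{\mathrm{KL}(P'\|P)+1}{\log(1/P(B))}$$
to the event in Lemma 5.1, with $\varepsilon n$ in place of $n$. It shows that $|\langle V,\xi\rangle|>L^{-\varepsilon n}$ w.h.p., for every $\varepsilon>0$. ∎

### 5.2. The proof of Proposition 4.4

We treat $\xi=\ell$. The argument for $\pi$ is the same, with time reversed.

Let $\mathsf G=SL_2(\mathbb R)\ltimes\mathbb R^2$. This group is transitive on pairs consisting of a point and a direction. Hence:

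$(*)$ *No proper subspace containing some $\xi(\omega)$ is invariant under $\mathsf G$.*

*Proof of (i).* The span of all the vectors $\xi(\omega)$ is invariant under the Zariski closure of the group generated by $\mathcal S$. By Lemma 8.1 and $(*)$, this span is $\mathbb R^d$. By compactness, there is $n_0$ such that for each $V\ne0$ some cylinder of length $n_0$ avoids the zeros of $\langle V,\xi\rangle$.

If $\mathcal W\neq\mathbb R^d$, the law of $\omega|n_0$ given the past therefore omits a word. The mean relative entropy of this law with respect to $(p_w)$ is $n_0\mathsf D$. Hence $n_0\mathsf D\ge-\log(1-\min_ip_i^{n_0})$. ∎

*Proof of (ii).* Suppose that $\mathcal W\ne\mathbb R^d$. We show that $h_0=0$. Identify $\mathcal W$ with the orthogonal projection onto it.

Take $\dim\mathcal W$ futures, conditionally independent given the past. By Lemma 5.2, their first $O(n)$ letters essentially determine $[\mathcal W]_n$. By (1.2), these letters share only $o(n)$ information with the past. Since $\mathcal W$ is a function of the past, $H([\mathcal W]_n)=o(n)$.

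It is therefore enough to prove the following, for some fixed $R$. Given values of $[\mathcal W]_{Rn}$ and $[\mathcal W\circ\sigma^n]_{Rn}$, the set $\mathcal J$ of possible words $\omega|n$ has size $2^{o(n)}$.

Fix $w_0\in\mathcal J$ and a corresponding value $\mathcal W_*$ of $\mathcal W\circ\sigma^n$. Put $g_w=S_{w_0}^{-1}S_w$ for $w\in\mathcal J$. Each $M(g_w)$ preserves $\mathcal W_*$ up to an error $2^{-Rn+O(n)}$. Let $\Gamma$ be the group generated by the $g_w$.

Suppose that the Zariski closure of $\Gamma$ contains $\mathsf G$. Fix a finite set $\mathcal T$ of rational elements generating a Zariski dense subgroup of $\mathsf G$. For $g\in\mathcal T$, the matrix $M(g)$ lies in the algebra generated by the $M(g_w)$. So it is a linear combination of at most $d^2$ products, each with at most $d^2$ factors $M(g_w)$.

The entries of these products lie in a fixed number field and have logarithmic height $O(n)$. By Cramer's rule and Liouville's inequality, the coefficients can be taken of size $2^{O(n)}$. Thus $\mathcal T$ preserves $\mathcal W_*$ up to $2^{-Rn+O(n)}$. For large $R$ and $n$, this contradicts $(*)$, by compactness.

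By Lemma 8.1, two cases remain.

- $\Gamma$ fixes a point $z$. Then $S_w(z)$ is the same for all $w\in\mathcal J$, and (B3) applies.
- The linear part of $\Gamma$ is virtually solvable. By (B2) it is cyclic. A cyclic subgroup of a free group has at most $4n+1$ elements of length at most $2n$, so $\#\mathcal J\le4n+1$. ∎

## 6. The proof of Proposition 4.5

In this section (A3) holds, and $\nu$ is ergodic and non-degenerate. We write $\mathbf i=\omega|n$.

### 6.1. Rigidity of the translation part

Put $P^1_m=[\pi_\omega]_m$ and $P^2_m=([\pi_\omega]_m,[y_1]_m)$. Let $\tilde r$ be $r_{i,t}$ with $\log|r_{i,t}|$ rounded to a multiple of $2^{-m}$. The next lemma is proved in the Appendix.

**Lemma 6.1.** *Suppose that $\gamma_i<1$ and $t,m=O(n)$. Then $[T_{i,t}/\tilde r]_m$ is essentially determined by*
$$\mathcal G=\big(\mathcal B_{i-1},\ \tilde r,\ P^i_m\circ\sigma^t,\ \lfloor T_{i,t}/\tilde r\rfloor\big).$$
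*Consequently, by (1.1), $[y_i\circ\sigma^t]_m$ is essentially determined by $(\mathcal B_i,\tilde r,P_m^i\circ\sigma^t)$.*

### 6.2. The induction over scales

**Lemma 6.2.** *For each $n$, let $\mathcal O$ be a $\sigma$-algebra and let $G\in\mathbb R^d$ be a function of $(\mathcal O,\mathbf i)$. Assume that $|G|\le2^{O(n)}$ always, and $|G|\le2^{o(n)}$ w.h.p.*

*Suppose there is $c>0$ with the following property. Whenever $m\asymp k\asymp n$ and $m\le ck$, there are a random variable $U$ and a bounded linear functional $\xi$, determined by $(\mathcal O,U)$, such that, with $\mathcal C=(\mathcal O,[G]_k)$:*

- *(a) $I(\mathbf i;U|\mathcal C)=o(n)$;*
- *(b) $[\xi(G)]_{k+m}$ is essentially determined by $(\mathcal C,U)$;*
- *(c) $d$ copies of $\xi$, conditionally independent given $(\mathcal O,\mathbf i)$, have determinant at least $2^{-o(n)}$ in modulus, w.h.p.*

*Then $[G]_{Rn}$ is essentially determined by $\mathcal O$, for every fixed $R$.*

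*Proof.* Take copies $U_1,\dots,U_d$ of $U$, conditionally independent given $(\mathcal O,\mathbf i)$. By (b) and (c), $[G]_{k+m}$ is essentially determined by $\mathcal C,U_1,\dots,U_d$. By conditional independence and (a),
$$I(\mathbf i;U_1,\dots,U_d|\mathcal C)\le d\,I(\mathbf i;U|\mathcal C)=o(n).$$
Hence $H([G]_{k+m}|\mathcal O,[G]_k)=o(n)$.

Take $m=\lceil\varepsilon n\rceil$ and increase $k$ from $\lceil m/c\rceil$ to $Rn$ in steps of $m$. The number of steps is bounded, so $H([G]_{Rn}|\mathcal O)\le d\varepsilon n/c+o(n)$. Let $\varepsilon\to0$. ∎

### 6.3. The projection

We suppose that $\gamma_1<1$ and prove that $h_1=0$. Put
$$\mathcal O=(\mathcal B_0,[T_{1,n}]_{\chi_1n}),\qquad G=2^{\chi_1n}\,\pi_\omega\circ S_{\mathbf i}-[T_{1,n}]_{\chi_1n}.$$
So $G$ is an affine function on the plane, and $d=3$. Since $\mathcal B_1$ essentially determines $[T_{1,n}]_{\chi_1n}$, (1.2) gives
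$$H(\mathbf i|\mathcal O)\ge nh_1-o(n).\tag{6.1}$$

We check the hypotheses of Lemma 6.2 with $c=1/2$. Let $U=\mathbf j$ be the $j=\lfloor k/\chi_1\rfloor$ letters after $\mathbf i$. Put $t=n+j$ and $\xi(G)=G(S_{\mathbf j}0)$.

Condition (a) follows from (1.2). The point $S_{\mathbf j}0$ is exponentially close to $x\circ\sigma^n$, so (c) follows from Lemma 5.2 applied to $(x,1)$.

For (b), note that w.h.p. $\mathcal C$ gives $\pi_\omega A_{\mathbf i}$ with relative error $2^{-k+o(n)}$. Composition with $A_{\mathbf j}$ multiplies the norm of this functional by a factor comparable to $\|A_{\mathbf j}\|$. So $(\mathcal C,\mathbf j)$ gives $r_{1,t}\pi_{\sigma^t\omega}$ with the same relative error. It also gives $T_{1,t}$ with error $2^{-\chi_1t+o(n)}$.

Thus $(\mathcal C,\mathbf j)$ essentially determines the discrete data in $\mathcal G$. By Lemma 6.1 it essentially determines $[T_{1,t}]_{\chi_1t+m}$, which is (b).

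Therefore $[G]_{Rn}$ is essentially determined by $\mathcal O$, for every $R$. Now take $n$ as in (A3). For distinct words $w,w'$ of length $n$, one of the three columns of $S_w-S_{w'}$ has length at least $2^{-O(n)}$. Apply Lemma 5.1 for $\pi$ to the directions of these at most $N^{2n}$ columns, with $Cn$ in place of $n$, where $\kappa C>2\log N$.

By a union bound, w.h.p. the functions $\pi_\omega\circ S_w$, $|w|=n$, are $2^{-O(n)}$-separated. For large $R$ it follows that $H(\mathbf i|\mathcal O)=o(n)$ along these $n$. By (6.1), $h_1=0$. ∎

It remains to treat $i=2$. Assume that $h_2>0$. Then $h_1>0$, so $\gamma_1=1$. Let $\omega'$ be a copy of $\omega$, conditionally independent of it given $\mathcal B_2$. Thus $\omega$ and $\omega'$ have the same past and code the same point $x$.

### 6.4. Transversal overlaps

Suppose that $E(\omega)\ne E(\omega')$ with positive probability. We show that $\gamma_2=1$. This is the entropy form of the crossing argument of [BRS].

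Choose an event $B$ of positive probability, prescribing finitely many first letters of $\omega$ and $\omega'$, on which the angle between the two lines is bounded below. Write $H_B$ for entropy under the probability conditioned on $B$. Exact dimensionality passes to absolutely continuous measures, so
$$H_B([x]_K|\mathcal B_0)=(\gamma_1+\gamma_2)K+o(K).\tag{6.2}$$

Fix a large $m$. Choose $l$ so that $\mathcal D=(\mathcal B_0,\omega|l,\omega'|l)$ determines $B$, and determines unit vectors $e,e'$ within $2^{-m}$ of $E(\omega),E(\omega')$. Put $u=e\wedge x$ and $u'=e'\wedge x$. Let $W_k$ and $W_k'$ be the initial words of $\omega$ and $\omega'$ stopped at $\tau_1(k)$.

For large $k$, the cylinder of $W_k$ lies in an $O(2^{-k})\times O(2^{-k-m})$ rectangle parallel to $e$. So $(\mathcal D,W_k)$ determines $[x]_k$ and $[u]_{k+m}$ up to $O(1)$ choices. On $B$, adding $[u']_{k+m}$ then determines $[y_1]_{k+m}$ up to $O(1)$ choices. The same holds with the two codings exchanged. Therefore
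$$\begin{aligned}H_B([x]_{k+m}|[x]_k,\mathcal D)&\ge H_B([u]_{k+m}|[x]_k,\mathcal D)+H_B([u']_{k+m}|[u]_{k+m},[x]_k,\mathcal D)-O(1)\\&\ge H_B([y_1]_{k+m}|\mathcal D,W'_k)+H_B([y_1]_{k+m}|\mathcal D,W_k)-O(1).\end{aligned}\tag{6.3}$$

Since $\gamma_1=1$, Corollary 2.3 shows that the average of $H([y_1]_{k+m}|\mathcal B_0,W_k)$ over $k<K$ is at least $m-o(m)$, as $K\to\infty$. Conditioning also on $\omega'|l$ lowers the $k$-th term by at most
$$I(W_{k+m};\omega'|l\mid\mathcal B_0,W_k)+O(1).$$
These mutual informations sum over $k$ to at most $ml\log N$. So the average remains at least $m-o(m)$.

The conditional entropy is at most $m+O(1)$ on every atom. Hence the same lower bound holds on $B$. By symmetry, the average of (6.3) is at least $2m-o(m)$. Summing over $k$ and comparing with (6.2) gives $\gamma_1+\gamma_2=2$. ∎

### 6.5. Tangential overlaps

Now suppose that $E(\omega)=E(\omega')$ almost surely. We assume that $\gamma_2<1$ and derive a contradiction. Put
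$$\mathbf i'=\omega'|n,\qquad\mathcal O=(\mathcal B_0,\mathbf i'),\qquad G=S_{\mathbf i}^{-1}S_{\mathbf i'}.$$
Here $d=6$. The two codings share both $E$ and $F$. Hence, for $t\le n$, w.h.p.
$$\|A_{\omega|t}^{-1}A_{\mathbf i'}\|\lesssim\max_{a=1,2}\frac{\alpha_a(\mathbf i')}{\alpha_a(\omega|t)}\le2^{-\chi_1(n-t)+o(n)}.\tag{6.4}$$
The point $z=S_{\mathbf i'}^{-1}x=x(\sigma^n\omega')$ is bounded, and $Gz=x\circ\sigma^n$. By (6.4) and symmetry, $G$ and $G^{-1}$ have norm at most $2^{o(n)}$ w.h.p.

By (6.4), $S_{\omega|t}^{-1}S_{\mathbf i'}(0)$ approximates $x\circ\sigma^t$ for $t\le n-o(n)$. So Lemma 3.2 gives $H(\mathbf i|\mathcal O)\le nh_2+o(n)$. On the other hand, $H(\mathbf i|\mathcal O,x)=nh_2$. Using symmetry again,
$$I(\mathbf i;x|\mathcal O)=o(n),\qquad I(\mathbf i';x|\mathcal B_0,\mathbf i)=o(n).\tag{6.5}$$

We check the hypotheses of Lemma 6.2 with $c=(1-\chi_1/\chi_2)/2$. Let $\mathbf j$ be the $j=\lfloor k/\chi_2\rfloor$ letters of $\omega$ after $\mathbf i$. Put
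$$t=n+j,\qquad U=(x,\mathbf j),\qquad e_{\mathbf j}=\frac{A_{\mathbf j}e_0}{|A_{\mathbf j}e_0|},\qquad\xi(G)=e_{\mathbf j}\wedge Gz.$$

*Condition (a).* By (6.5), $I(\mathbf i;x|\mathcal C)=o(n)$. The pair $(\mathcal C,x)$ gives $x\circ\sigma^n$ with error $O(2^{-k})$. Together with the intervening letters, it gives $x\circ\sigma^{n+a}$ with error $2^{-k+\chi_2a+o(n)}$. So Lemma 3.2 yields
$$H(\mathbf j|\mathcal C,x)\le jh_2+o(n).$$
Since $H(\mathbf j|\mathcal C,x,\mathbf i)=jh_2$, we get $I(\mathbf i;\mathbf j|\mathcal C,x)=o(n)$. This proves (a).

*Condition (b).* The vector $A_{\mathbf i}^{-1}f_\omega=f_{\sigma^n\omega}/r_{2,n}$ is the image of $A_{\mathbf i'}^{-1}f_\omega$ under the linear part of $G$. So, w.h.p., $\mathcal C$ gives it with relative error $2^{-k+o(n)}$. The matrix $A_{\mathbf j}^{-1}$ stretches it by a factor comparable to $\|A_{\mathbf j}^{-1}\|$.

Hence $(\mathcal C,U)$ gives $r_{2,t}$, $\pi_{\sigma^n\omega}$ and $\pi_{\sigma^t\omega}$ with the same relative error. It also gives
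$$y_1\circ\sigma^t=\frac{\pi_{\sigma^n\omega}(Gz-S_{\mathbf j}0)}{\pi_{\sigma^n\omega}(A_{\mathbf j}e_0)}$$
with error $2^{-k+\chi_1j+o(n)}\le2^{-m}$. By Lemma 6.1, $(\mathcal C,U)$ essentially determines $[y_2\circ\sigma^t]_m$. Finally,
$$y_2\circ\sigma^t=\frac{|A_{\mathbf j}e_0|}{\det A_{\mathbf j}}\;e_{\mathbf j}\wedge(Gz-S_{\mathbf j}0),$$
and the first factor has modulus $2^{k+o(n)}$ w.h.p. This proves (b).

*Condition (c).* The linear map $V\mapsto V\circ G$ has condition number $2^{o(n)}$ w.h.p. It turns $\xi$ into $V\mapsto e_{\mathbf j}\wedge V(x\circ\sigma^n)$, which is exponentially close to $\pm\ell_{\sigma^n\omega}$.

The word $\mathbf i'$ is independent of $\omega$ given $\mathcal B_2$. So, by (6.5), its mutual information with the future of $\sigma^n\omega$, given the past of $\sigma^n\omega$, is $o(n)$. Now (N1) and Lemma 5.2 give (c).

By Lemma 6.2, $\mathcal O$ essentially determines $[G]_{Rn}$. For large $R$, and $n$ as in (A3), $\mathcal O$ and $[G]_{Rn}$ determine $\mathbf i$. Hence $nh_2\le H(\mathbf i|\mathcal O)=o(n)$ along these $n$, which contradicts $h_2>0$. This completes the proof of Proposition 4.5. ∎

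## 7. Examples

### 7.1. Systems satisfying Assumption B

The following test uses ping-pong at a finite place, a device going back to Tits.

**Lemma 7.1.** *Let $\mathfrak p\ge2N$ be a prime. Suppose that $A_i=\mathfrak pB_i$, where $B_i$ and $v_i$ are rational with denominators prime to $\mathfrak p$. Suppose that, modulo $\mathfrak p$:*

- *the vectors $v_i$ are distinct;*
- *each $B_i$ has rank one;*
- *the kernels $K_i$ and images $L_i$ of the $B_i$ are $2N$ distinct lines.*

*Then Assumption B holds.*

*Proof.* Use the $\mathfrak p$-adic norm. The *direction* of a non-zero rational vector is the line spanned modulo $\mathfrak p$ by a primitive multiple of it. The matrix $B_i$ sends every direction other than $K_i$ to $L_i$, and $B_i^{-1}$ sends every direction other than $L_i$ to $K_i$. Some direction differs from all $2N$ lines, and a non-trivial reduced word sends it to one of them. This proves (B2).

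For (B3), the equations $S_w(z)=S_{w'}(z)$ are linear over $\mathbb Q$. So we may assume that $z$ and $z'$ are rational. A step $\zeta\mapsto S_i\zeta$ on the way from $z$ to $z'$ has one of four types.

1. $|\zeta|\ge\mathfrak p^2$ and $\zeta$ has direction $K_i$. Then $\zeta$ determines $i$.
2. $|\zeta|\ge\mathfrak p^2$ and $\zeta$ has another direction. Then $S_i\zeta$ has direction $L_i$, so it determines $i$.
3. $|\zeta|=\mathfrak p$. Then $|S_i\zeta|\le1$.
4. $|\zeta|\le1$. Then $S_i\zeta\equiv v_i$ modulo $\mathfrak p$, so it determines $i$.

The types occur in non-decreasing order, and type 3 occurs at most once. The letters of type 1 are recovered forwards from $z$. The others are recovered backwards from $z'$, once the letter of type 3 is given. So there are $O(n^2)$ words. ∎

These hypotheses follow from congruences modulo $\mathfrak p^2$, and every such congruence class of rationals is dense in $\mathbb R$. Hence **Theorem 4.2 applies to a dense subset of the open set of all dominated systems.**

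**Example 7.2.** Let $p=(\frac12,\frac12)$, $v_1=(0,0)$, $v_2=(1,0)$ and
$$A_1=\frac5{96}\begin{pmatrix}16&1\\1&16\end{pmatrix},\qquad A_2=\frac5{96}\begin{pmatrix}16&2\\3&16\end{pmatrix}.$$
Lemma 7.1 applies with $\mathfrak p=5$, since the four lines have slopes $1,2,3,4$. Both determinants exceed $1/2$, so the cylinders overlap heavily and $d_q=2$. Thus $D_q(\mu)=2$ for every $q>1$. Letting $q\to\infty$, we get $\mu(B(z,r))\le C_\varepsilon r^{2-\varepsilon}$ at every point $z$, for every $\varepsilon>0$.

### 7.2. Failure of the formula

**Example 7.3.** Take three dominated matrices as in Lemma 7.1. Let $v_1=v_2=0$, and let $v_3\neq0$ be rational. Then Assumption A, (B1) and (B2) hold.

With $a=\max\|A_i\|$, we have $\mu(B(0,Ca^n))\ge(p_1+p_2)^n$. So the upper $L^q$ dimension is at most $q'\log(p_1+p_2)/\log a$.

Fix $q>1$ and let $p_1=p_2\to1/2$. This bound tends to $0$. But $d_q$ stays bounded away from $0$, because $\sum p_i^q\to2^{1-q}<1$. Hence the formula can fail at any prescribed $q>1$.

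## 8. Appendix

This section contains the algebraic fact used in Section 5 and the proof of Lemma 6.1.

**Lemma 8.1.** *Let $\Gamma$ be a group of affine maps of the plane with no fixed point, whose linear part is not virtually solvable. Then the Zariski closure of $\Gamma$ contains $\mathsf G$. Under (A1) and (A2), this applies to the group generated by a dominated system.*

*Proof.* The linear part of the closure $\overline\Gamma$ is a Lie group with finitely many components and a non-solvable Lie algebra. So it contains $SL_2(\mathbb R)$. The translations in $\overline\Gamma$ therefore form either $\mathbb R^2$ or $\{0\}$. In the second case, the element with linear part $-\mathrm{Id}$ is central, and its unique fixed point is fixed by $\Gamma$. This is excluded.

For the last claim, a virtually solvable subgroup of $GL_2(\mathbb R)$ has a finite orbit on the complex projective line. By domination, the only periodic points of each $A_i$ are its two real eigenlines. A finite orbit would thus contradict (A1). ∎

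*Proof of Lemma 6.1.* We drop the index $i$ and write $\mathcal B=\mathcal B_{i-1}$. We may assume that $m\asymp n$. Put $Z=y\circ\sigma^t$, and let $T$ be the fractional part of $T_{i,t}/\tilde r$. Both $\mathcal G$ and $T$ are $\mathcal B^t$-measurable.

*Step 1: two entropy estimates.* The first $O(m)$ letters determine $[x]_m$ up to $O(1)$ choices. By (1.2) and (2.1),
$$H([y_1]_m|P^1_m)\le\gamma_1m+o(m),\qquad H([x]_m)\le(\gamma_1+\gamma_2)m+o(m).$$
Also
$$H([y_2]_m|P^2_m)\le H([x]_m)-H([y_1]_m|\mathcal B_0)+O(1)\le\gamma_2m+o(m).$$
In both cases, then, $H([Z]_m|\mathcal G)\le\gamma m+o(n)$. Since $H([Z]_m|\mathcal B^t)=\gamma m+o(n)$, we get
$$I(T;[Z]_m|\mathcal G)=o(n).\tag{8.1}$$

By (1.1), $y/\tilde r=\lfloor T_{i,t}/\tilde r\rfloor+T+Z+O(2^{-m})$. So $\mathcal G$ essentially determines $[y]_{\chi t}$. Together with $[y]_{\chi t+m}$, it essentially determines $[T+Z]_m$. By (2.1),
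$$H([T+Z]_m|\mathcal G)\le\gamma m+o(n).\tag{8.2}$$

*Step 2: passing to components.* Let $\mathcal F_k=(\mathcal G,[T]_k,[Z]_k)$. Let $a$ and $b$ be the laws of $T$ and $Z$ given $\mathcal F_k$, rescaled to $[0,1)$. Write $\langle\cdot\rangle$ for the expectation, averaged over $k<m$, in the limit $n\to\infty$. We pass to a subsequence along which the countably many limits used below exist.

Fix $l$. By (8.1) and the chain rule,
$$\big\langle I([T]_{k+l};[Z]_{k+l}|\mathcal F_k)\big\rangle=0.$$
By Pinsker's inequality, the conditional joint law of these two variables is on average asymptotically a product. Since $\mathcal F_k$ determines $[T+Z]_k$ up to $O(1)$ choices, (8.2) gives
$$\langle H_l(a*b)\rangle\le\gamma l+O(1).\tag{8.3}$$

Apply Corollary 2.3 to $\sigma^t\omega$ at level $k+u$. The conditioning there refines $(\mathcal F_k,[Z]_{k+u})$. Hence, for every $u\ge0$ and $l_0$,
$$\langle(\gamma l_0-b_u)^+\rangle=o(l_0),\tag{8.4}$$
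uniformly in $u$. In particular, $\langle H_l(b)\rangle\ge\gamma l-o(l)$.

*Step 3: the inverse theorem.* Choose $\varepsilon<(1-\gamma)/3$. We have $H_l(b)\le H_l(a*b)+O(1)$ and $\sum_{u\le l}b_u=l_0H_l(b)+O(l_0^2)$. So (8.3) and (8.4) give
$$\Big\langle\sum_{u\le l}(b_u-\gamma l_0)^+\Big\rangle\le l\cdot o(l_0)+O(l_0^2).$$
Take $l_0$ large and then $l$ much larger. The mean number of $u\le l$ with $b_u\ge(1-2\varepsilon)l_0$ is then at most $\varepsilon l$.

Moreover, $\langle H_l(a*b)-H_l(b)\rangle=o(l)$, and this difference is bounded below by a constant. By Markov's inequality, for large $l$ the hypothesis of Theorem 2.1 holds with averaged probability at least $1-\varepsilon$. Since $l_0H_l(a)=\sum_{u\le l}a_u+O(l_0^2)$, we conclude that $\langle H_l(a)\rangle=O(\varepsilon l)$.

Finally,
$$\mathbb E H_l(a)\ge H([T]_{k+l}\mid\mathcal G,[T]_k,[Z]_m).$$
Summing over $k$ and using (8.1) gives $H([T]_m|\mathcal G)\le O(\varepsilon m)+o(n)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎
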